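\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\CX}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\oW}{{\overline{W}}}
\newcommand{\hY}{\widehat{Y}_0}
\newcommand{\tom}{\tilde\omega}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fix}{\operatorname{Fix}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Degenerate $K3$ surfaces and $G_2$-manifolds]{Degenerate $K3$ surfaces
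and the sharp bound on the Betti numbers of twisted connected sum
$G_2$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The twisted connected sum construction produces compact 7-manifolds with
holonomy $G_2$ from pairs of projective threefolds fibred by anticanonical
$K3$ surfaces. We prove that every twisted or extra-twisted connected sum
satisfies $b^2+b^3\le 983$. The bound is attained, and the twisted connected
sums attaining it have $(b^2,b^3)=(0,983)$, $(240,743)$ or $(480,503)$.

The result follows from a sharp inequality for the threefolds, proved with no
assumption on their singular fibres. In particular, the Betti numbers of a
simply-connected asymptotically cylindrical Calabi--Yau threefold with
cross-section $S^1\times K3$ add up to at most $504$. We bound the vanishing
cohomology of each fibre by the order of vanishing of an automorphic form of
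Borcherds.
\end{abstract}

\maketitle

\section{Introduction}

Little is known about the values that the Betti numbers $b^2,b^3$ of a compact
7-manifold with holonomy $G_2$ can take. The first examples are due to
Joyce~\cite{Jo}. The great majority of those now known are {\em twisted
connected sums}, introduced by Kovalev~\cite{Ko}. These are assembled from two
{\em building blocks}: projective threefolds $\oW$ containing an anticanonical
$K3$ surface $D$ with trivial normal bundle. Kovalev and Lee~\cite{KL} obtained
blocks from non-symplectic involutions of $K3$ surfaces, studied the
`geography' of the resulting Betti numbers, and posed the problem of finding
further blocks. Their examples have $b^2\le24$ and $b^3\le239$. Blocks were
later constructed from semi-Fano threefolds~\cite{CHNP} and from toric
data~\cite{Br}, and a recent search~\cite{BHL} lists over 500 million matching
pairs. There is also an `extra-twisted' version of the
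construction~\cite{No,GN}.

In this paper we determine how large the Betti numbers can become when
{\em all} building blocks are allowed. We prove that every twisted or
extra-twisted connected sum satisfies
\[
b^2+b^3\le 983,
\]
and that this is sharp (Theorem~\ref{g2}). The underlying result
(Theorem~\ref{main}) is the inequality
\[
d(\oW)+h^{1,2}(\oW)\le 240,
\]
where $d(\oW)$ is the dimension of the kernel of
$H^2(\oW\setminus D)\to H^2(D)$. Equality forces one of the two terms to
vanish. The case $d(\oW)=240$ is realized by an analogue of the Kovalev--Lee
construction, with an automorphism of order 42 in place of an involution. Our
method does not apply to general compact $G_2$-manifolds, for which the
existence of a bound remains open.

The numbers above have a counterpart for compact Calabi--Yau threefolds. The
toric hypersurfaces classified by Kreuzer and Skarke~\cite{KS} have
$h^{1,1}+h^{1,2}\le502=2\cdot240+22$, and the extremal ones are assembled from
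two `halves'~\cite{CCS}. Explicit bounds for elliptic Calabi--Yau threefolds are
given in \cite{Ta,BL}. The double cover of a block branched along two smooth
anticanonical divisors is a $K3$-fibred Calabi--Yau threefold, so the existence
of some bound for blocks follows from the boundedness theorem of~\cite{EFG}; see
also \cite{BDS,Xu}. That argument gives no value for the bound, and we do not
use it.

Our proof compares two sums over the singular fibres of the anticanonical pencil.
The dimensions of their vanishing cohomology add up to a known function of the
Betti numbers. The orders of vanishing of an automorphic form add up to its
weight. We use the forms introduced into the study of families of $K3$ surfaces
by Borcherds, Katzarkov, Pantev and Shepherd-Barron~\cite{BKPS}. For nodal
fibres the comparison is immediate. The difficulty is that a fibre may be
non-reduced and may have hundreds of components. We first split it by local
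deformations, as one does for fibred surfaces. We then count the components of a
fibre which does not split by a form of the McKay correspondence~\cite{IR},
expressed through the weight function of Musta\c t\u a and Nicaise~\cite{MN}.

The paper is organized as follows. In \S\ref{sum} we state the two theorems and
deduce the bound for 7-manifolds from the bound for blocks. The automorphic form
is chosen in \S\ref{form}. Degenerations and their deformations are studied in
\S\ref{degen}, and the components of a fibre are described in \S\ref{comp}. The
local inequality, and with it Theorem~\ref{main}, is proved in \S\ref{local}.
Extremal examples are given in \S\ref{examples}. A short appendix collects the
numerical values used in \S\ref{local}.

\section{Connected sums and their Betti numbers}
\label{sum}

Cohomology has real coefficients unless stated otherwise, and $b(\cdot)$ denotes
the sum of all Betti numbers. We write $H$ for the hyperbolic plane and
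$L=2(-E_8)\oplus3H$ for the $K3$ lattice.

\begin{defi}
A {\em building block} is a simply-connected compact K\"ahler threefold $\oW$
together with a smooth $K3$ surface $D\in|-K_\oW|$ whose normal bundle is
holomorphically trivial.
\end{defi}

Such a threefold is projective, with $h^{2,0}=0$ \cite[proposition~2.2]{KL}. As
$H^1(\mco_\oW)=0$, the surface $D$ is a fibre of a morphism
$f:\oW\to\CP^1$, and $K_{\oW/\CP^1}=f^*\mco(1)$. Put $W=\oW\setminus D$. Let
$N\subset H^2(D,\Z)\cong L$ be the primitive closure of the image of
$H^2(\oW,\Z)$. It has signature $(1,r-1)$ for some $1\le r\le20$. Set
\[
T=N^\bot,\qquad d=d(\oW)=b^2(\oW)-1-r .
\]
The non-zero Betti numbers of $W$ are $b^0=1$, $b^2=d+r$,
$b^3=b^3(\oW)+22-r$ and $b^4=d+1$ \cite[\S2]{KL}, so
\begin{equation}\label{bW}
b(W)=2d+b^3(\oW)+24 .
\end{equation}

\begin{theorem}\label{main}
Every building block satisfies
\[
2d(\oW)+b^3(\oW)\le480 .
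\]
If equality holds, then $N\cong H\oplus(-E_8)$ and $(d,b^3)$ is $(0,480)$ or
$(240,0)$. Both cases occur.
\end{theorem}

\begin{remark}
Every simply-connected asymptotically cylindrical Calabi--Yau threefold with
cross-section $S^1\times K3$ is of the form $W$ \cite{HHN}. By~\eqref{bW}, the
largest total Betti number of such a threefold is $504$.
\end{remark}

Take two blocks $(\oW_j,D_j)$. The end of $W_j\times S^1$ has cross-section
$D_j\times S^1\times S^1$. Let $\zeta_j$ be the coordinate on the circle around
$D_j$ and $\xi_j$ the coordinate on the external circle. A {\em twisted
connected sum} is obtained by gluing the two ends. The gluing map interchanges
the circles and identifies $D_1$ with $D_2$ by a hyper-K\"ahler
rotation~\cite{Ko,CHNP}. For an {\em extra-twisted connected sum}~\cite{No,GN}
one first divides $W_j\times S^1$ by a free diagonal action of a finite cyclic
group, which acts on the cross-section by translations of the torus. The tori
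are then identified by an isometry for which $d\xi_1,d\xi_2$ are linearly
independent, and hence so are $d\zeta_1,d\zeta_2$.

In both constructions the K\"ahler classes $\kappa_j\in N_j\otimes\mathbb R$ are
linearly independent vectors of the common positive 3-plane of hyper-K\"ahler
classes. The orthogonal complement of $\kappa_j$ in this 3-plane is orthogonal
to $N_j$.

\begin{theorem}\label{g2}
Every twisted or extra-twisted connected sum $M$ satisfies
\[
b^2(M)+b^3(M)\le983 .
\]
For a twisted connected sum, equality holds precisely when $(b^2,b^3)$ is
$(0,983)$, $(240,743)$ or $(480,503)$. Each of these pairs is realized by a
simply-connected twisted connected sum with holonomy $G_2$.
\end{theorem}

\begin{proof}[Proof, assuming Theorem~\ref{main}]
The examples are given in \S\ref{examples}. In this proof $N_j,T_j$ denote real
vector spaces. Let $M_j$ be the two halves of $M$, and let $A_j$ be the image of
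$H^*(M_j)$ in the cohomology of the neck $K3\times T^2$. By
\cite[lemma~2.6]{KL},
\[
A_j=(H^0\oplus N_j\oplus H^4)\otimes\langle1,d\xi_j\rangle\ \oplus\
T_j\otimes\langle d\zeta_j,\,d\zeta_j\wedge d\xi_j\rangle ,
\]
where $H^i=H^i(K3)$. This subspace has half the total dimension. Passing to a
finite quotient leaves it unchanged and can only decrease the kernel of
$H^*(M_j)\to A_j$. By~\eqref{bW} and Theorem~\ref{main}, that kernel has
dimension at most $2(b(W_j)-24)\le960$. The Mayer--Vietoris sequence gives
\begin{equation}\label{MV}
2+2b^2(M)+2b^3(M)\le b(M)\le1920+2\dim(A_1\cap A_2).
\end{equation}

The space $N_1\cap N_2$ is negative-definite and $T_1\cap T_2$ is non-degenerate
with positive index one. Write $H^2=(N_1\cap N_2)\oplus(T_1\cap T_2)\oplus H'$
orthogonally; both $A_j$ split accordingly. Each of $H^0$ and $H^4$ contributes
$1$ to $\dim(A_1\cap A_2)$. Each of $N_1\cap N_2$ and $T_1\cap T_2$ contributes
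its own dimension. The contribution of $H'$ lies in $H'\otimes H^1(T^2)$ and is
at most $\dim H'$. Thus $\dim(A_1\cap A_2)\le24$, and \eqref{MV} gives the bound.

Suppose that equality holds for a twisted connected sum. Then both blocks are
extremal, and $H'=(N_1\cap T_2)\oplus(T_1\cap N_2)$. So the orthogonal
projections onto $N_1$ and $N_2$ commute. They preserve $L$, because the two
lattices are unimodular. Hence $L\cap N_1\cap N_2$ is an even unimodular
negative-definite lattice of rank less than 10, that is, $0$ or $-E_8$. It is
orthogonal to the hyper-K\"ahler classes, so it has no vector of square $-2$ and
must vanish. Therefore $b^2(M)=d(\oW_1)+d(\oW_2)$ by
\cite[theorem~2.5]{KL}, and this is $0$, $240$ or $480$.
\end{proof}

\section{An automorphic form on the period domain}
\label{form}

Fix $N$ and $T$ as above and put
\begin{equation}\label{B}
B=480+2\rk T=524-2r\ge484 .
\end{equation}
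A {\em root} is a vector of square $-2$. Let $l(T)$ be the minimal number of
generators of the discriminant group of $T$, so that $l(T)\le\min(r,22-r)$. Let
$\Lambda=3(-E_8)\oplus2H$.

\begin{prop}\label{lattice}
There is a primitive embedding $T\to\Lambda$ such that the root system $R$ of
the orthogonal complement $U$ has the following properties.
\begin{enumerate}
\item[(a)] Some component of $R$ has Coxeter number at least $5$.
\item[(b)] $24+|R|\le B$, with equality only if $N\cong H\oplus(-E_8)$.
\end{enumerate}
\end{prop}

\begin{proof}
The lattice $T\oplus(-A_4)$ has $\rk+l\le27$, so it embeds primitively in
$\Lambda$ \cite[corollary~1.12.3]{Ni1}. This gives a lattice $U$ of rank $r+6$
satisfying~(a). Any lattice in the genus of $U$ is also the complement of a
primitive embedding of $T$.

Suppose that $r\le10$. A root system of rank at most 16 has at most 480 roots,
with equality only for $2E_8$ and $D_{16}$. If $U=-D_{16}$, replace it by
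$(-E_8)\oplus(-D_8)$, which is in the same genus. Then (b) holds, and equality
forces $r=10$ and $U$ unimodular.

Suppose that $r\ge11$. It suffices to achieve (a) with $|R|\le440$. Put
$\kappa=\frac12\rk U\ge\frac{17}2$. By Siegel's formula~\cite{Si}, the weighted
average number of roots in the genus of $U$ is
\[
\frac{(2\pi)^\kappa}{\Gamma(\kappa)\sqrt{|\det U|}}\prod_p\delta_p ,
\]
where $\delta_p$ is the $p$-adic density of solutions of $-x^2/2=1$. If
$U\otimes\Z_p$ has a unimodular summand of rank $n$, then the normalized Gauss
sums modulo $p^j$ have modulus at most $p^{-jn/2}$. Hence
$\delta_p\le(1-p^{1-n/2})^{-1}$. We can always take $n\ge\rk U-l(T)\ge6$, so
$\delta_p\le\frac43<\sqrt p$. For $p\nmid\det U$ we can take $n=2\kappa$. The
function $(2\pi)^\kappa/\Gamma(\kappa)$ decreases for $\kappa\ge7$ and is less
than 434 at $\frac{17}2$. So the average is at most
$434\,\zeta(\frac{15}2)<440$, and some $U'$ in the genus has fewer than 440
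roots.

We next join $U$ to $U'$ by a chain of lattices of this genus, consecutive ones
meeting in index two. Each $U\otimes\Z_p$ has a summand $H$, so the genus is a
single spinor genus. By strong approximation \cite[\S104]{OM}, we may assume
that $U'$ agrees with $U$ at all odd primes and that
$U'\otimes\Z_2=\gamma(U\otimes\Z_2)$, with $\gamma$ in the image of the spin
group. The group generated by $O(U\otimes\Z_2)$ and the isometry
$\operatorname{diag}(2,\frac12)$ of $H\otimes\Q_2$ is open and unbounded. It
therefore contains $\gamma$, by a theorem of Tits~\cite{Pr}. A word for $\gamma$
in these generators gives the chain.

Take the first lattice of the chain with at most 440 roots. If it is $U$, we are
done. Otherwise it contains an index two sublattice of a lattice with more than
440 roots. The fixed subalgebra of an inner involution of a semisimple Lie
algebra has dimension at least the number of positive roots. So our lattice has
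at least $220-26$ roots. A component of a root system has as many roots as its
rank times its Coxeter number, and (a) follows.
\end{proof}

Fix such an embedding and set $w=12+\frac12|R|$, so that $2w\le B$. We recall
the facts that we need from \cite[\S10, example~2]{Bo} and \cite[\S2]{BKPS}.
Write $\ee(z)=\exp(2\pi\sqrt{-1}z)$.

On a connected component of
$\{\omega\in\Lambda\otimes\CX:\omega^2=0,\ \omega\cdot\bar\omega>0\}$ there is
a holomorphic function $\Phi$, homogeneous of degree $-12$. It is invariant up
to sign under the isometries of $\Lambda$ preserving that component. Its zeros
are simple and lie exactly on the hyperplanes orthogonal to roots. Let
$e\in\Lambda$ be primitive and isotropic. A splitting
$\Lambda=H\oplus(e^\bot/e)$ identifies the slice $\omega\cdot e=1$ with a tube
domain in $(e^\bot/e)\otimes\CX$, and there
\begin{equation}\label{fourier}
\Phi(\tau)=\sum_v\pm\,\eta(v\cdot\tau)^{24},\qquad
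\eta(z)^{24}=\ee(z)\prod_{n>0}(1-\ee(nz))^{24}.
\end{equation}
Here $v$ runs over those primitive isotropic vectors in the closed positive cone
of $e^\bot/e$ which are orthogonal to no root.

Divide $\Phi$ by $\prod\alpha\cdot\omega$, taken over the positive roots of $R$,
and restrict to $T\otimes\CX$. Call the result $\Phi_T$ and put
$\Psi=\Phi_T^2$. Then $\Psi$ is homogeneous of degree $-2w$. It is invariant
under isometries of $L$ which fix $N$ pointwise and preserve the component. It
vanishes only on rational hyperplanes, and it vanishes on $\alpha^\bot$ for
every root $\alpha\in T$.

\begin{lemma}\label{cusp}
Let $e\in T$ be primitive and isotropic. Let $\lambda\ne0$ be a rational vector
in the closed positive cone of $(T\cap e^\bot)/e$, and put
$x_\lambda=w^{-1}\inf_v v\cdot\lambda$, with $v$ as in~\eqref{fourier}.
\begin{enumerate}
\item[(a)] If $\lambda^2>0$, then $\lambda^2\le101\,x_\lambda^2$.
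\item[(b)] If $\lambda$ is $\ell$ times a primitive isotropic vector $e_1$,
then $\ell\le\frac{72}5x_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $R$ as a subset of $e^\bot/e$, orthogonal to $\lambda$. Let its
components have $n_j$ positive roots and Coxeter numbers $h_j$, and put
$n=\sum n_j=w-12$. The projection of $v$ to the span of $R$ is a regular
integral weight.

(a) This weight is at least as long as the Weyl vector $\varrho$, and
$|\varrho|^2=\sum n_j(h_j+1)/6$. As $v^2=0$, the component of $v$ orthogonal to
$R$ has square at least $|\varrho|^2$. The reverse Cauchy--Schwarz inequality
gives $(v\cdot\lambda)^2\ge|\varrho|^2\lambda^2$. It remains to check that
$(n+12)^2\le101|\varrho|^2$. Proposition~\ref{lattice}(a) gives
$|\varrho|^2\ge(n+10)/2$, which suffices for $n\le36$. Since $R$ has rank at
most 25, we have $\sum n_jh_j\ge2n^2/25$. Thus $|\varrho|^2\ge n(n+12)/75$,
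which suffices for $n\ge36$.

(b) For $\alpha\in R$, all vectors $\alpha+je_1$ are roots. Hence $v\cdot\alpha$
is not divisible by $v\cdot e_1$, so $v/(v\cdot e_1)$ projects into the interior
of an alcove. This forces $v\cdot e_1\ge h$, where $h=\max h_j\ge5$. Now $R$ has
rank at most 24, so $w\le12+12h\le\frac{72}5h$.
\end{proof}

\section{Degenerations of $K3$ surfaces and their deformations}
\label{degen}

Let $\Delta$ be a small disc with coordinate $s$. By a {\em degeneration} we
mean the germ at $s=0$ of a projective morphism $f:X\to\Delta$ with the
following properties.
\begin{itemize}
\item $X$ is a smooth threefold with a nowhere-vanishing holomorphic 3-form
$\Omega$, and $X_s$ is a $K3$ surface for $s\ne0$.
\item We are given sufficiently ample line bundles $L_1,\dots,L_r$ on $X$, and
a marking of one smooth fibre taking their classes to a basis of $N\otimes\Q$.
\item For $\omega=\Omega/ds$, the function $\Psi(\omega)$ on the punctured disc
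$\Delta^*$ is defined and not identically zero.
\end{itemize}
The sheaves $R^if_*\mco_X$ are torsion-free~\cite{Kol}, so $H^1(X,\mco_X)=0$.

Let $\mu$ be the monodromy on $H^2(X_s)$, and let $k+1$ be the number of
components of $X_0$. By the decomposition theorem, the total dimension of the
vanishing cohomology is
\begin{equation}\label{sigma}
\sigma:=\dim H^*(X,X_s)=2k+b^3(X_0)+\rk(\mu-1).
\end{equation}
Note that $k=\dim H^4(X,X_s)$ and $\rk(\mu-1)\le\rk T\le21$.

\subsection{An equivariant model}

Make a base change $s=t^m$ with $m$ large and sufficiently divisible. Let
$G=\langle g\rangle$ be its Galois group, with $g^*t=\ee(1/m)t$.

\begin{lemma}\label{model}
The pulled-back family has a projective $G$-equivariant model $Y$ with trivial
canonical bundle and reduced central fibre $Y_0$. Away from finitely many Du Val
points of $Y_0$, the pair $(Y,Y_0)$ has simple normal crossings. Distinct
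components of $Y_0$ in one $G$-orbit are disjoint.
\end{lemma}

\begin{proof}
The semistable model of~\cite{KKMS} is obtained from a subdivision of the dual
complex of a normal crossing model of $X$. It is therefore equivariant, and
components in one orbit are disjoint. Run a $G$-equivariant minimal model
program over the disc \cite{KM,Fu}. The result $Y$ is terminal, the pair
$(Y,Y_0)$ is dlt, and no new intersections of components are created. The
divisor $K_Y$ is vertical and nef, hence trivial.

The sum of each orbit of components is $\Q$-Cartier. So each component is
$\Q$-Cartier, and thus Cartier \cite[lemma~5.1]{Ka}. The double curves are
normal and are cut out by two Cartier divisors, so $(Y,Y_0)$ has simple normal
crossings along them. Elsewhere $Y_0$ is Gorenstein and log terminal, that is,
Du Val.
\end{proof}

Let $\tom$ be a generator of the relative dualizing sheaf of $Y$. Up to a unit,
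$\omega=s^{-\theta}\tom$ for a rational number $\theta$. Put $c=1-\theta$, so
that $\Omega=s^c\,\tom\wedge dt/t$ up to a unit. Writing $A$ for log
discrepancy, we obtain
\begin{equation}\label{weight}
A_X(v)=A_{(Y,Y_0)}(v)+c\,v(s)
\end{equation}
for each divisorial valuation $v$ centred in $X_0$, extended to $Y$ without
rescaling (cf.~\cite{MN}). Thus $c$ is the log canonical threshold of $X_0$, and
$0\le\theta<1$. As $\Omega$ is invariant, $g^*\tom=\ee(-c)\tom$ on $Y_0$. Let
$I$ be the denominator of $c$. Then $\mu$ has an eigenvalue of order $I$ on $T$,
so $\phi(I)\le\rk T$, where $\phi$ is Euler's function.

Let $\hY$ be the minimal resolution of the Du Val points of $Y_0$; the group $G$
acts on it. As $\mu^m$ is unipotent, $\hY$ is the central fibre of a small
resolution of $Y$, which is a Kulikov model. We use the classification of these
models and their monodromy; see \cite[\S1]{FS}.

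In {\em type I}, $\mu$ has finite order and $\hY$ is a $K3$ surface. Otherwise
\[
\tfrac1m\log\mu^m:\ y\mapsto(y\cdot e)\lambda-(y\cdot\lambda)e
\]
with $e,\lambda$ as in Lemma~\ref{cusp}. In {\em type II}, $\lambda=\ell e_1$
and $\hY$ is a chain of surfaces with at most $m\ell$ elliptic double curves.
The two ends are rational and the other components are elliptic ruled. In
{\em type III}, $\lambda^2>0$ and the dual complex is a sphere with
$m^2\lambda^2$ triangles. Each component is rational, and its double curves form
a cycle of rational curves.

\begin{prop}\label{order}
The function $\Psi(\omega)$ extends holomorphically over $s=0$. Define
\[
\nu=\frac1{2w}\ord_0\Psi(\omega),\qquad x=\nu-\theta .
\]
Then $x\ge0$. In type II, $\ell\le\frac{72}5x$. In type III,
$\lambda^2\le101x^2$.
\end{prop}

\begin{proof}
Up to a unit, $\Psi(\omega)=s^{2w\theta}\Psi(\tom)$. In type I the period of
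$\tom$ converges in the domain of $\Psi$, so $\Psi(\tom)$ is bounded.

In the other types $\tom\cdot e$ is a unit. By the nilpotent orbit
theorem~\cite{Sc}, the tube coordinate is
$\tau=\lambda\log s/(2\pi\sqrt{-1})+\tau_0(t)$ with $\tau_0$ holomorphic. Up to
a non-zero constant, $\Phi_T$ is obtained by differentiating $\Phi$ once along
each positive root of $R$ and then restricting. So its Fourier series involves
only positive multiples of the vectors $v$ in~\eqref{fourier}. The series
converges absolutely and locally uniformly, whence
$\Phi_T(\tau)=O(|s|^{wx_\lambda})$. Thus $x\ge x_\lambda$, and
Lemma~\ref{cusp} applies.
\end{proof}

\subsection{Splitting a singular fibre}

A {\em deformation} is a holomorphic family $X^u\to\Delta$, for $u$ in a small
disc, with $X^0=X$ and with extensions of the $L_j$. The form $\Omega$ extends
as well. For small $u$, the germs of $X^u$ at points of $\Delta$ are
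degenerations. The invariants $\sigma$ and $k$ of these germs add up to those of
$X$, because the pair $(X,X_s)$ does not change topologically. The same holds
for $\nu$, by the argument principle. Each germ has $\theta$ at most that of
$X$, by semicontinuity of the log canonical threshold.

\begin{defi}
A degeneration with $\sigma>0$ is {\em atomic} if, for every deformation and all
small $u$, some fibre of $X^u$ has the same $\sigma$ and $\theta$ as $X_0$.
\end{defi}

There are finitely many possible values of $\theta$. Induction on
$(\sigma,\theta)$ gives the following.

\begin{lemma}\label{split}
For every degeneration there are finitely many atomic ones whose invariants
satisfy $\sum\sigma_j=\sigma$, $\sum k_j=k$ and $\sum\nu_j\le\nu$. \qed
\end{lemma}

To exploit atomicity we need enough deformations. Let $\cH$ be the flat bundle
on $\Delta^*$ with fibres $H^2(X_s,\CX)$, and let $\cE=F^1\cH/F^2\cH$. Denote by
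$\cH_\beta$ the Deligne extension whose sections have Hodge norm
$O(|s|^{-\beta-\epsilon})$ for all $\epsilon>0$. Let $\cE_\beta$ be the induced
extension of $\cE$. A number $\beta\in[0,1)$ is an {\em exponent} with
multiplicity $\dim\cE_\beta/\cE_{<\beta}$. By~\cite{Sc}, the eigenvalues of
$\mu$ are $\ee(\pm\theta)$ together with $\ee(\beta)$ for the twenty exponents.

By Saito's decomposition theorem \cite[2.3.7, 5.3.1]{Sa}, the filtered complex
$Rf_*(\Omega_X^\bullet,F)$ is a direct sum of de Rham complexes of pure Hodge
modules. The summands are two constant modules, the minimal extension
$\mathcal M$ of $\cH$, and Hodge structures supported at $0$ in degrees
$2,3,4$. These last have dimensions $k$, $b^3(X_0)$, $k$. The second graded
piece gives decompositions of $\mco_\Delta$-modules
\begin{equation}\label{saito}
R^2f_*\Omega^2_X=\mco_\Delta\oplus\CX^k,\qquad
R^1f_*\Omega^2_X=\mathcal C\oplus H^{2,1}(X_0).
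\end{equation}
Here $\mathcal C$ is the cokernel of
$\nabla:\operatorname{gr}^2_F\mathcal M\to
\operatorname{gr}^1_F\mathcal M\otimes\Omega^1_\Delta$. Over $\Delta^*$ it
equals $(\cE/\mco\,\omega')\,ds$, where $\omega'=\nabla_s\omega$. Since
$F^1\mathcal M\supset F^1\cap\cH_{<1}$, every section of $\cE_{<1}\,ds$ defines
a section of $\mathcal C$ over the whole disc. We identify $T_X$ with
$\Omega^2_X$ by contraction with $\Omega$.

\begin{prop}\label{unob}
Let $\xi\in H^1(X,T_X)$ satisfy $\xi\cup c_1(L_j)=0$ in $H^2(X,\mco_X)$ for all
$j$. For every $n$ there is a deformation whose Kodaira--Spencer class is
congruent to $\xi$ modulo $s^n$.
\end{prop}

\begin{proof}
We first extend $(X,f,L_j)$ order by order in $u$. Let
$\operatorname{ob}\in H^2(X,\Omega^2_X)$ be the obstruction to extending the
complex structure at some stage. Applying the deformed $\bar\partial$-operator
twice to a smooth extension of $f$ shows that $df\wedge\operatorname{ob}=0$.
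The map $df\wedge:R^2f_*\Omega^2_X\to R^2f_*\Omega^3_X$ is an isomorphism over
$\Delta^*$. So $\operatorname{ob}$ lies in the summand $\CX^k$
of~\eqref{saito}.

We now argue as in~\cite{Cl}. Since $H^1(X,\mco_X)=0$, the deformation already
constructed carries a closed holomorphic volume form. Extend the almost complex
structure and this $(3,0)$-form smoothly to the next order. The $(2,2)$-part of
its exterior derivative represents $\pm\operatorname{ob}$. Hence
$\operatorname{ob}$ integrates to zero over each component $D_i$ of $X_0$. The
classes $c_1(L_1)c_1(D_j)$ lie in $\CX^k$, and the matrix
$(L_1\cdot D_i\cdot D_j)$ has rank $k$ by Zariski's lemma. So these integrals
detect every element of $\CX^k$, and $\operatorname{ob}=0$.

The function $f$ now extends because $H^1(X,\mco_X)=0$. The obstructions to
extending the $L_j$ lie in $H^2(X,\mco_X)^r$. Cup product with the $c_1(L_j)$
maps $H^1(X,\Omega^2_X)$ onto this space: use the classes
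$a(s)\,df\wedge c_1(L_i)$ and the non-degeneracy of $N$. So a change in the
extension of $X$ removes these obstructions.

The $L_j$ embed the resulting formal deformation in a product of projective
spaces. This gives a formal map $b_0(s)+u\,b_1(s,u)$ to a Hilbert scheme, with
$b_0$ convergent. By Artin approximation, $b_1$ can be replaced by a convergent
series agreeing with it to any given order. By the Artin--Rees lemma, this
changes the Kodaira--Spencer class only by a multiple of a high power of $s$.
\end{proof}

\begin{prop}\label{atomic}
Let $X$ be atomic.
\begin{enumerate}
\item[(a)] $b^3(X_0)=0$.
\item[(b)] At most one exponent exceeds $\theta$, counted with multiplicity. In
types II and III none does.
\item[(c)] Either $\theta=0$ or $\theta\ge\frac16$. In type II, $c=1/I$ with
$I\in\{1,2,3,4,6\}$. In type III, $c\in\{1,\frac12\}$.
\item[(d)] If $\theta=0$, then $\mu$ is unipotent in types II and III, and is a
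reflection or the identity in type I.
\end{enumerate}
\end{prop}

\begin{proof}
(a) In any deformation, all the homology of $X^u$ is carried by one fibre. So
every holomorphic 3-form on $X^u$ is exact, and in particular
$H^{3,0}(X_0)=0$. Differentiating $[\Omega^u]=0$ at $u=0$ shows that the
Kodaira--Spencer class has zero component in the summand $H^{2,1}(X_0)$
of~\eqref{saito}. On the other hand, this summand is annihilated by $s$, and
$R^2f_*\mco_X$ is torsion-free. So Proposition~\ref{unob} realizes each of its
elements as such a component. Hence it is zero.

(b) We may assume that $\mu\ne1$. In any deformation, exactly one point of
$\Delta$ has non-trivial monodromy, so this point is a holomorphic function
$s(u)$. At the other critical values the variation of Hodge structure extends
and $\omega$ is bounded. In the coordinates $(s-s(u),u)$ we thus have a
variation of Hodge structure on a punctured bidisc. The section $\omega$ lies in
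its Deligne extension $\cH_\theta$, because it does so on each slice. This
extension is preserved by $\nabla_u$. Returning to the coordinates $(s,u)$, we
find that $\nabla_u\omega\in\cH_\theta+\CX\omega'$ at $u=0$.

Over $\Delta^*$ the Kodaira--Spencer class is the image of
$\pm\nabla_u\omega\,ds$ in $\mathcal C$. Apply Proposition~\ref{unob} to the
sections of $\cE_{<1}\,ds$ orthogonal to $N$; the exponents on $N$ itself are
zero. We obtain
\[
\cE_{<1}=\cE_\theta+\mathcal L,
\]
where $\mathcal L\subset\cE_{<1}$ consists of the meromorphic multiples of
$\omega'$. The module $\mathcal L$ is cyclic and $s\,\cE_{<1}\subset\cE_\theta$,
so $\dim\cE_{<1}/\cE_\theta\le1$.

In types II and III the logarithm of the monodromy does not annihilate the limit
of $F^2$. Hence $s\omega'$ lies in $\cE_\theta$ and not in $\cE_{<\theta}$. It
therefore generates $\mathcal L$, and $\cE_{<1}=\cE_\theta$.

(c) If $0<\theta<\frac16$, then $I\ge7$, and there is $a$ prime to $I$ with
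$\frac14\le a/I<\frac12$. As $\mu$ is defined over $\Q$, both $a/I$ and $1-a/I$
are exponents. This contradicts (b). The top weight quotient of the limit mixed
Hodge structure has rank two in type II and rank one in type III, which
restricts $I$ as stated. In type II with $\theta\ne0$, the $(1,2)$-part of this
quotient supplies the exponent $1-\theta$. So $\theta\ge\frac12$ and $c=1/I$.

Part (d) is immediate from (b).
\end{proof}

\section{The components of a singular fibre}
\label{comp}

Let $i$ be an integer with $1\le i\le1/c$; we may assume that $m>1/c$. At a
fixed point of $g^i$ where $(Y,Y_0)$ has normal crossings, $g^i$ preserves each
branch of $Y_0$. So there are coordinates $y_1,y_2,y_3$ with
\[
t=y_1\cdots y_p,\qquad (g^i)^*y_j=\ee(\alpha_j)y_j,\qquad 0\le\alpha_j<1 .
\]
Call $\alpha_1,\dots,\alpha_p$ the {\em vertical} weights and the others
{\em horizontal}. At a fixed point on an exceptional curve of $\hY$, take the
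two weights on the tangent plane as horizontal and $i/m$ as the vertical weight.
Modulo $\Z$, the vertical weights add up to $i/m$ and the horizontal ones to
$-ci$.

\begin{defi}
A {\em sector of multiplicity $i$} is a $G$-orbit of connected components of the
fixed locus of $g^i$ in $\hY$ whose vertical weights add up to exactly $i/m$ and
whose horizontal weights add up to exactly $1-ci$.
\end{defi}

If $i<1/c$, no double curve is fixed pointwise and every fixed curve gives a
sector. If $i=1/c$, a sector fixes pointwise a component, a double curve or a
triple point.

\begin{prop}\label{sectors}
The number of sectors is at least $k+1$. If $b^3(X_0)=0$ and $C$ is a curve
fixed pointwise by $g^i$ with $i<1/c$, then the image of $C$ in $\hY/G$ is
rational.
\end{prop}

\begin{proof}
As $X$ is smooth, the components of $X_0$ correspond to the $\Z$-valued
divisorial valuations $v$ with $v(s)>0$ and $A_X(v)=1$. Put $i=v(s)$ and extend
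$v$ to $Y$; the extension is unique up to $G$. By~\eqref{weight},
\begin{equation}\label{crepant}
v(t)=i/m,\qquad A_{(Y,Y_0)}(v)=1-ci .
\end{equation}
In particular $i\le1/c$. The element $g^i$ lies in the inertia group of $v$, and
it multiplies the leading term of any function $y$ by $\ee(v(y))$. So it fixes
the centre of $v$ pointwise.

Suppose that the centre is not a Du Val point, and take coordinates as above at
a general point of it. Then $v(y_j)\equiv\alpha_j$ modulo $\Z$. The log
discrepancy of $v$ with respect to $\{y_1y_2y_3=0\}$ is
$1-ci-\sum_{j>p}v(y_j)$. This is a non-negative integer less than one, so it is
zero and $v$ is monomial. By~\eqref{crepant} all $v(y_j)$ are less than one, so
$v(y_j)=\alpha_j$. Thus the centre of $v$ gives a sector, and this sector
determines $v$.

Now let $v_1,\dots,v_n$ be the valuations centred at the orbit of a Du Val point
$q$, with multiplicities $i_j$. We claim that there are at least $n$ sectors in
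the exceptional curves over this orbit. Write $Y$ near $q$ as
$\{F(y,t)=0\}\subset\CX^4$, with the stabilizer $G_q$ acting linearly. By finite
determinacy we may take $F$ to be a polynomial. Consider, near the origin,
\[
\cY=\{F(y,\epsilon t)=0\}/G_q ,
\]
and let $E$ and $\cY_0$ be the reduced divisors $t=0$ and $\epsilon=0$. Then
$\cY_0=(Y_0\times\CX)/G_q$, while for $\epsilon\ne0$ the family is trivial with
fibre $Y/G_q$. By inversion of adjunction, $(\cY,E+\cY_0)$ is log canonical, and
its only log canonical centres are $E$, $\cY_0$ and their intersection.

The $v_j$ define divisors $V_j$ over $\cY$, centred on the $\epsilon$-axis, with
log discrepancies $1-ci_j\in(0,1)$ for $(\cY,E)$. By
\cite[corollary~1.4.3]{BCHM} there is a $\Q$-factorial model $\cY'\to\cY$
extracting exactly these divisors. The crepant pull-back of the boundary is
$E'+\cY_0'+\sum ci_jV_j$. It follows that the Cartier divisor $\cY'_0$ is normal
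and birational to $\cY_0$.

The restrictions of the $V_j$ to $\cY'_0$ are linearly independent. Indeed, a
combination restricting to zero is numerically trivial over the origin. By
specialization of curves it is so over the generic point of the axis, and then
it vanishes by the negativity lemma. So these restrictions have at least $n$
distinct components $V$. No such $V$ lies in $E'$, since it would then give a log
canonical centre at the origin. By adjunction, $V$ has log discrepancy
$1-c\ord_V(s)$ for $(\cY_0,E\cap\cY_0)$. Thus $\ord_V$ satisfies
\eqref{crepant} on $Y_0\times\CX$, and hence on its crepant resolution
$\hY\times\CX$. The previous paragraph on monomial valuations now applies there,
and proves the claim.

Finally, let $C$ be as in the statement; we may assume that it is not
exceptional. The monomial valuation along $C$ with weights $(i/m,1-ci)$ is
$\Z$-valued on invariant functions and satisfies~\eqref{crepant}. So it gives a
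component of $X_0$ dominating the image of $C$. The group $H^3(X_0)$ surjects
onto $H^3$ of a resolution of that component. Hence this resolution has
$b^1=0$, and the image of $C$ is rational.
\end{proof}

In type III we shall also use the following count. It will be applied after a
quadratic base change, so it does not assume a smooth model with trivial
canonical bundle. Call a $\Z$-valued divisorial valuation {\em essential} if
$v(s)=1$ and $A_{(Y,Y_0)}(v)=0$.

\begin{lemma}\label{essential}
Consider a projective family over $\Delta$ with $K3$ fibres over $\Delta^*$, of
type III. Suppose that a unit multiple of $\tom$ is $G$-invariant. Then there
are at most $\frac12\lambda^2+2$ essential valuations.
\end{lemma}

\begin{proof}
Let $n\ge2$ be their number. On a normal crossing model extracting all of them,
the form $\tom\wedge ds$ is holomorphic and vanishes exactly along the
non-essential components. So a minimal model $X'$ is terminal with trivial
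canonical bundle, and $X'_0$ is reduced with $n$ components. The pair
$(X',X'_0)$ is log canonical.

After a small analytic modification we may assume that all analytic local rings
of $X'$ are factorial \cite[\S4 and lemma~5.1]{Ka}. Suppose that three branches
of $X'_0$ pass through a point. A singular terminal Gorenstein point carries a
divisor of log discrepancy two, so $X'$ is smooth there. Blowing up the point
shows that $X'_0$ has a normal crossing triple point. Let $\tau$ be the number
of these points. After the base change, each of them is the centre of
$(m-1)(m-2)/2$ components of $Y_0$. As $Y_0$ has $\frac12m^2\lambda^2+2$
components and $m$ may be arbitrarily large, $\tau\le\lambda^2$.

The normalization of a component of $X'_0$, with its conductor, is crepant
birational to a component of $Y_0$ with its double curves. So the conductor is a
cycle of rational curves. Replace each component by a polygon with one side for
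each of these curves, and glue the sides as in $X'_0$. A side glued to itself is
folded at its midpoint, because the gluing negates the residue of $\tom$. We
obtain a closed connected surface.

The corners meeting at a vertex are distinct branches of $X'_0$ at one point. So
the number $n_p$ of corners at a vertex $p$ is at most three, with equality for
at most $\tau$ vertices. The Euler characteristic is at least
$n-\sum_p(n_p/2-1)$, summed over the vertices which have corners, and it is at
most two. Hence $n\le2+\tau/2$.
\end{proof}

\section{The local inequality}
\label{local}

\begin{theorem}\label{key}
An atomic degeneration with $\nu\le1$ satisfies $\sigma\le B\nu$. If equality
holds, then either $k=0$ and $2w=B$, or $k=240$ and $\nu=\frac{41}{42}$.
\end{theorem}

We treat the three types in turn. By Proposition~\ref{atomic}(a),
$\sigma=2k+\rk(\mu-1)$. When $\theta\ge\frac12$ it is enough to prove
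\begin{equation}\label{goal}
k\le240\,\nu+\phi(I)(\theta-\tfrac12).
\end{equation}
Indeed, \eqref{goal} and \eqref{B} give
$\sigma\le2k+\rk T\le480\nu+2\theta\rk T\le B\nu$, and strictness
in~\eqref{goal} gives $\sigma<B\nu$.

\subsection{Type I}
\label{typeI}

Write $S=\hY$, and put $\chi_i=\chi(\Fix(g^i)/G)$. By
Proposition~\ref{sectors}, for $i<1/c$ the space $\Fix(g^i)/G$ consists of
points and rational curves. So there are at most $\chi_i$ sectors of
multiplicity $i$. There is a sector of multiplicity $1/c$ only if $c=1/I$ and
$g^I$ acts trivially on $S$, and it is then $S$ itself.

Decompose $H^*(S,\Q)$ into irreducible $G$-modules $V_q$, where $V_q$ has
dimension $\phi(q)$ and eigenvalues of order $q$. One of the summands is $V_I$.
Let $q'$ be the product of the primes dividing $q$, and let $\varepsilon(q)$ be
$1$ or $-1$ according as their number is even or odd. The Lefschetz formula
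gives
\[
\chi_i=\frac1m\sum_{j=1}^m\operatorname{tr}\bigl(g^{\gcd(i,j)}\mid H^*(S)\bigr).
\]
The contribution of $V_q$ is multiplicative in $q$. For $q=p^a>1$ it is $-1$ if
$\gcd(q,i)=p^{a-1}$ and zero otherwise. Therefore
\begin{equation}\label{contrib}
\text{$V_q$ contributes $\varepsilon(q)$ to $\chi_i$ if $q/\gcd(q,i)=q'$, and
$0$ otherwise.}
\end{equation}
In particular, $\chi_i\le24$ and $\chi_i\le25-\phi(I)$. For $I>1$ the
contribution of $V_I$ to $\Sigma:=\sum_{i=1}^{I-1}\chi_i$ is
$\varepsilon(I)\phi(I')$. The values of $\phi$ used below are in the Appendix.

\smallskip
{\em Case 1: $\theta=0$.}
There is a sector, so $g$ acts trivially on $S$ and $k=0$. Then $Y/G$ has
central fibre $Y_0$, and $\mu$ lies in the Weyl group of its Du Val points. As
$\sigma>0$, Proposition~\ref{atomic}(d) shows that $\mu$ is the reflection in a
vanishing root $\alpha$, and $\sigma=1$. This root lies in $T$ and is orthogonal
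to the limit period. So $\Psi(\omega)$ vanishes at $0$, and
$\nu\ge1/2w\ge1/B$. Equality forces $2w=B$.

\smallskip
{\em Case 2: $\frac16\le\theta<\frac12$.}
Only $i=1$ occurs. Hence $k\le23$ and $\sigma\le67<B/6$.

\smallskip
{\em Case 3: $\frac18\le c\le\frac12$.}
Here $k\le24/c<240(1-c)$.

\smallskip
In the remaining cases $c<\frac18$, so $240\,\theta>210$.

\smallskip
{\em Case 4: $c=a/I$ with $a\ge2$.}
We have $k<I(25-\phi(I))/a$. The numerator is at most 546, and at most 273 if
$I$ is odd. Since $a=2$ forces $I$ to be odd, $k<182$.

\smallskip
{\em Case 5: $c=1/I$ and $g^I$ acts trivially on $S$.}
Let $0<i<I$. An isolated fixed point of $g^i$ is also one of $g^{I-i}$, and its
two sums of horizontal weights add up to two. So it gives a sector for exactly
one of these elements. A fixed curve contributes $2$ to $\chi_i$. Hence there
are exactly $1+\Sigma/2$ sectors, and
\[
2k\le\Sigma\le(I-1)(24-\phi(I))+\varepsilon(I)\phi(I').
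\]
For $I=42$ this reads $k\le240$, which is \eqref{goal} with $\theta$ in place of
$\nu$. Equality in \eqref{goal} then requires $k=240$ and
$\nu=\theta=\frac{41}{42}$. For $I=30$ or $60$, the right side is
$480\,\theta-8$. For all other $I$ it is at most
$432\,\theta+20<480\,\theta$.

\smallskip
{\em Case 6: $c=1/I$ and $g^I$ acts non-trivially on $S$.}
Now $k\le\Sigma-1$, and $g^I$ is symplectic. Its coinvariant lattice $P$ is
negative-definite, of rank 8 if $g^I$ is an involution and of rank at least 12
otherwise~\cite{Ni2}. It follows that $\phi(I)\le12$.

Each summand $V_q$ of $P\otimes\Q$ has $q\nmid I$. It can contribute positively
only when $\varepsilon(q)=1$. If such a $q$ is odd, then $\phi(q)\ge8$. If it is
even, then \eqref{contrib} is non-zero for at most $I/2$ values of $i<I$, and
$\phi(q)\ge4$ unless $q=6$. So $P$ contributes at most $\frac14I\rk P$ to
$\Sigma$, and at most $\frac18I\rk P$ when $6\mid I$. Thus
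\begin{equation}\label{case6}
\Sigma\le(I-1)(16-\phi(I))+\phi(I)+
\begin{cases}2I,&6\nmid I,\\ I,&6\mid I.\end{cases}
\end{equation}
If $6\nmid I$, the right side is at most 200. If $6\mid I$ and $I\ne30$, it is
at most 218, while $240\,\theta\ge220$.

Let $I=30$. If $\rk P\ge12$, then $\Sigma\le29\cdot4+45$. If $\rk P=8$, its
summands have $q=4$, $12$ or $20$, contributing at most $0$, $5$ or $6$
respectively. So $\Sigma\le29\cdot8+10-8=234$. In both cases
$k<232+8(\frac{29}{30}-\frac12)$, and \eqref{goal} is strict.

\subsection{Type II}

Here $c=1/I$ with $I\in\{1,2,3,4,6\}$. The Euler characteristics of the
components of $\hY$ add up to 24. In each elliptic ruled component, the two
double curves are disjoint sections forming an anticanonical divisor. So every
fibre of the ruling is a chain of rational curves joining them, and the total
number of nodes in these fibres is the Euler characteristic of the component.
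The rulings identify all the double curves with one elliptic curve $C$.

Let $i<I$ and put $f_i=|1-\ee(i/I)|^2$. We claim that the number of sectors of
multiplicity $i$ is at most
\begin{equation}\label{II}
25+f_i+f_i\,i\ell .
\end{equation}
By Proposition~\ref{sectors} and the Lefschetz formula, a $g^i$-invariant
component $E$ contains at most $b(E)$ sectors. If $g^i$ reverses the chain, all
its fixed points lie in the middle component $E$. Then
$b(E)=\chi(E)+8\le26$, and the claim holds.

Otherwise $g^i$ acts on $C$ with multiplier $\ee(-i/I)$, so it has $f_i$ fixed
points. Over each of them, the fibres of the rulings join into one invariant
chain of rational curves $\Gamma_1,\dots,\Gamma_n$. Adjoin to this chain the
invariant directions $\Gamma_0$ and $\Gamma_{n+1}$ transverse to $C$ in the two
end components. The weights at the two ends of each curve are opposite. At the
point $\Gamma_j\cap\Gamma_{j+1}$ the two weights add up to $\delta_j$ modulo
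$\Z$, where $\delta_j=i/m$ on a double curve and $\delta_j=1-ci$ elsewhere.

We can therefore choose real numbers $a_j$ with $a_{j+1}-a_j=\delta_j$ such that
the weights at that point are $-a_j$ and $a_{j+1}$ modulo $\Z$. The curve
$\Gamma_j$ is fixed exactly when $a_j\in\Z$. The point is an isolated sector
exactly when the open interval $(a_j,a_{j+1})$ contains an integer. So the chain
carries at most $1+\sum\delta_j$ sectors. The double curves contribute at most
$i\ell$ to this sum, and each other node contributes less than one. Adding over
the $f_i$ chains and the two end components gives at most $24+f_i(1+i\ell)$
sectors, which proves the claim.

If there is a sector of multiplicity $I$, then $g^I$ preserves each component
and acts trivially on $C$. The same argument over a general point of $C$ shows
that there are at most $I\ell+1$ such sectors.

Recall that $\ell\le\frac{72}5x$, and that $x\le c$ because $\nu\le1$. For
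$I=6$ we have $(f_i)=(1,3,4,3,1)$, so
\[
k\le137+42\ell\le137+605x<200+240x=240\nu\qquad(x\le\tfrac16).
\]
For $I=2,3,4$ we get
\[
k\le83+20\ell\le83+288x<120+240x\le240\nu\qquad(x\le\tfrac12).
\]
For $I=1$ the monodromy is unipotent by Proposition~\ref{atomic}(d). So $\ell$
is a positive integer and $\rk(\mu-1)=2$. As $k\le\ell$, we obtain
$\sigma\le4\ell\le58x<B\nu$.

\subsection{Type III}

If $\theta=0$, then $\mu$ is unipotent. So $\rk(\mu-1)=2$, and
$2\log\mu=\mu-\mu^{-1}$ is integral, whence $\lambda^2\ge\frac12$. By
Proposition~\ref{order}, $\frac1{15}<x\le1$. The components of $X_0$ are
essential by~\eqref{weight}. Lemma~\ref{essential} now gives
\[
\sigma\le\lambda^2+4\le101x+60x<B\nu .
\]

Let $\theta=\frac12$. The base change of degree two replaces $\lambda$ by
$2\lambda$, so it has $n\le2\lambda^2+2$ essential valuations. Each sector of
multiplicity two defines one of them, namely the monomial valuation with its
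weights. So there are at most $n$ such sectors.

We count the sectors of multiplicity one. As $g$ negates $\tom$, it fixes no
triple point. For a component $E$ of $\hY$, let $\chi_E$ be the Euler
characteristic of the fixed locus of $g$ in the complement of the double curves.
Then
\begin{equation}\label{acampo}
\sum\nolimits_E\chi_E\le24 .
\end{equation}
To see this, apply the Lefschetz formula to the nearby cycles on $Y_0$; the
double curves contribute nothing. It expresses $\sum\chi_E$ as the trace of $g$
on the cohomology of the nearby fibre, with the vanishing lattices of the Du Val
points replaced by the lattices of exceptional curves. This is the trace of an
operator of finite order on a space of dimension 24.

If no fixed curve in $E$ meets a double curve, then $E$ contains at most
$\chi_E$ sectors away from the double curves. Suppose that some fixed curve in
$E$ does meet one. The weights on $E$ at that point are $0$ and $\frac12$, so
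$g^2$ acts trivially on $E$, and $E$ is a sector of multiplicity two. Moreover
$g$ reverses the cycle of double curves in $E$. It therefore preserves at most
two of them and has at most four fixed points on the cycle. The fixed curves are
rational, so at most $\chi_E+3$ sectors meet the complement of this cycle in
$E$.

There remain isolated sectors on a double curve. Their weights are
$(\alpha,\beta,\frac12)$ with $\alpha+\beta=1/m$. Then $g^2$ has weights
$(2\alpha,2\beta,0)$, so the double curve is a sector of multiplicity two. It
contains only two fixed points of $g$.

Together with~\eqref{acampo}, this gives at most $24+3n$ sectors of multiplicity
one. As $x\le\frac12$,
\[
k\le23+4n\le31+8\lambda^2\le31+404x<120+240x=240\nu .
\]
This completes the proof of Theorem~\ref{key}. \qed

\subsection{From the local inequality to building blocks}

\begin{proof}[Proof of Theorem~\ref{main}]
Deformations of the pair $(\oW,D)$ are unobstructed~\cite{Ia}. Since
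$T_\oW(-D)\cong\Omega^2_\oW$, there is an exact sequence
\[
H^1(T_\oW(-\log D))\to H^1(T_D)\to H^2(\Omega^2_\oW),
\]
whose last map is dual to the restriction $H^{1,1}(\oW)\to H^{1,1}(D)$. So the
deformations of the pair realize all small $N$-polarized deformations of $D$.
They are again building blocks with the same $N$, $d$ and $b^3$. We may
therefore assume that $\operatorname{Pic}D=N$. Then $\Psi$ does not vanish at the
period of $D$.

The germs of $f$ are now degenerations in the sense of \S\ref{degen}. By
Proposition~\ref{order}, $\Psi(\omega)\,\omega^{\otimes2w}$ is a non-zero
holomorphic section of $(f_*K_{\oW/\CP^1})^{\otimes2w}=\mco(2w)$. Hence
$\sum\nu=1$, summed over the points of $\CP^1$.

Let $F\subset W$ be a smooth fibre. Then $H^*(W,F)$ is the direct sum of the
local vanishing cohomologies, and $H^*(W)\to H^*(F)$ has rank $r+2$.
By~\eqref{bW},
\begin{equation}\label{global}
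\sum\sigma=2d+b^3(\oW)+2\rk T,\qquad\sum k=d .
\end{equation}
Lemma~\ref{split} and Theorem~\ref{key} give $\sum\sigma\le B=480+2\rk T$, which
is the required inequality.

If equality holds, then the atomic degenerations of Lemma~\ref{split} have
$\sum\nu_j=1$, and each of them is extremal in Theorem~\ref{key}. At most one
has $\nu_j=\frac{41}{42}$, and at least one does not. So $d\in\{0,240\}$ and
$2w=B$. Proposition~\ref{lattice}(b) then gives $N\cong H\oplus(-E_8)$. Both
values of $d$ are realized in the next section.
\end{proof}

\section{Extremal examples}
\label{examples}

The two blocks below correspond to the halves of the Calabi--Yau threefolds with
Hodge numbers $(11,491)$, $(251,251)$ and $(491,11)$; see \cite{CCS,Br}. We
claim no novelty for them, but give a direct verification.

Let $u,z,x,y$ be coordinates on $\mathbb P(1,6,14,21)$, and consider the
surfaces
\begin{equation}\label{E12}
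y^2+x^3+z^7+\sum t_n\,x^az^bu^n=0,
\end{equation}
where $0\le a\le1$, $0\le b\le5$ and $n=42-14a-6b>0$. The rational curve $u=0$
passes through three singular points, of types $A_1$, $A_2$ and $A_6$, which can
be resolved simultaneously. This gives ten smooth rational curves spanning
$H\oplus(-E_8)$. Taking $t_n\in H^0(\CP^1,\mco(n))$, we obtain a $K3$ fibration
with relative canonical bundle $\mco(1)$. It has a section, so the threefolds
$\oW$ and $W$ below are simply-connected.

\begin{example}
Choose the $t_n$ general. The total space $\oW$ is smooth by Bertini's theorem.
Its fibres are irreducible with isolated singularities, so $d=0$. The critical
points are the common zeros of \eqref{E12} and its derivatives in $x,y,z$ on the
chart $u=1$. Giving the base coordinate weight one, we count them by the
weighted B\'ezout theorem:
\[
\sum\sigma=\frac{42\cdot28\cdot21\cdot36}{1\cdot14\cdot21\cdot6}=504 .
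\]
Since $\rk T\le12$, formula \eqref{global} gives $b^3(\oW)\ge480$. So
$(d,b^3)=(0,480)$.
\end{example}

\begin{example}
Take $t_{42}=s^{41}$ and all other $t_n$ zero. The total space is smooth over
$s\ne0$, and the fibre at $s=\infty$ has one singular point, with Milnor
number~12.

Let $S$ be the $K3$ surface $y^2+x^3+z^7+1=0$. It has a purely non-symplectic
automorphism $g$ of order 42. Putting $s=t^{42}$ identifies our family over
$\CX^*$ with $(S\times\CX^*)/\Z_{42}$, for an action which preserves the volume
form of $S\times\CX$. We fill in the fibre at $s=0$ by a projective crepant
resolution of $(S\times\CX)/\Z_{42}$ \cite{BKR}, and call the result $\oW$.

A line bundle which is relatively ample over $\CX$ restricts on the general
fibre to a positive combination of the ten curves. The complement of these
curves in the fibre at infinity is affine, so the bundle is ample there too, by
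Nakai's criterion. Thus $\oW$ is projective, and it is a building block.

Here $H^*(S,\Q)=V_1^{12}\oplus V_{42}$. By the McKay correspondence
and~\eqref{contrib}, the fibre at $0$ has Euler characteristic
$\sum_{i=1}^{42}\chi_i=12\cdot42-12=492$. This also equals
$24+2k-b^3(X_0)-12$. So $d=k\ge240$, and therefore $(d,b^3)=(240,0)$.
\end{example}

Both blocks have $N=H\oplus(-E_8)$, and $N\oplus N$ embeds primitively in $L$.
Their deformations are algebraic and, as shown above, realize an open set of
$N$-polarized $K3$ surfaces. They therefore realize a Zariski open set. By
\cite[theorem~5.3(a)]{KL} (see also \cite[\S6]{CHNP}), any two of them can be
deformed to a matching pair with $N_1$ orthogonal to $N_2$. The resulting
twisted connected sum is simply-connected with holonomy $G_2$, and
\[
b^2(M)=d_1+d_2,\qquad b^3(M)=b^3(\oW_1)+b^3(\oW_2)+d_1+d_2+23
\]
by \cite[theorem~2.5]{KL}. The three choices give $(0,983)$, $(240,743)$ and
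$(480,503)$. This completes the proofs of Theorems \ref{main} and~\ref{g2}.

\appendix
\section*{Appendix. Orders of eigenvalues}

Table~\ref{orders} lists the largest integer $I$ for each value
$2\le\phi(I)\le21$. The next largest integers with $\phi(I)=8,12,16$ are
$24,36,48$. So $I(24-\phi(I))\le432$ unless $I$ is $30$, $42$ or $60$. For odd
$I$ we have $\phi(2I)=\phi(I)$, so $I(25-\phi(I))\le546/2$.

\begin{table}[h]
\caption{Values used in Cases 4 and 5 of \S\ref{typeI}}\label{orders}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
\hline
$\phi(I)$&2&4&6&8&10&12&16&18&20\\ \hline
largest $I$&6&12&18&30&22&42&60&54&66\\ \hline
$I(24-\phi(I))$&132&240&324&480&308&504&480&324&264\\ \hline
$I(25-\phi(I))$&138&252&342&510&330&546&540&378&330\\ \hline
\end{tabular}
\end{table}

Table~\ref{six} gives the right side of \eqref{case6} for all $I\ge9$ with
$\phi(I)\le12$, other than $I=30$.

\begin{table}[h]
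\caption{Values used in Case 6 of \S\ref{typeI}}\label{six}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
\hline
$I$&9&10&11&12&13&14&15&16&18\\ \hline
bound&104&132&92&148&86&164&150&160&194\\ \hline\hline
$I$&20&21&22&24&26&28&36&42&\\ \hline
bound&200&134&180&216&164&176&188&218&\\ \hline
\end{tabular}
\end{table}

\end{document}
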